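\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{,}{;}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\KL}[2]{D\left(#1\,\middle\|\,#2\right)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\avg}{\frac1N\sum_i}

\begin{document}

\title{Random Nets Without a Potential: Polynomial Mixing for the Synchronous Asymmetric Sherrington--Kirkpatrick Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Networks of binary units with independent, asymmetric random couplings are a standard model for neural and other systems far from equilibrium. Their update probabilities are not the conditionals of any joint distribution, and their steady state is known only as the limit of a Markov chain. Mean-field arguments from the 1980s predict that such networks remain ergodic at all temperatures, but they do not say how long a finite network takes to reach its steady state. Here, we prove that the synchronous network with Gaussian couplings and no external field mixes from every initial state in polynomial time, at every positive temperature. The proof uses no formula for the steady state. We treat the couplings as parameters drawn from a prior, simulate the chain, hide a few of the fields that it has used, and study the posterior distribution of what remains. This gives an inequality that repeatedly halves the relative entropy between a worst-case run and a randomly started one, until only a logarithmic amount is left.
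\end{abstract}

\section{Introduction}

Many systems of interacting units have no energy function. The influence of one neuron, gene, or actor on another need not be returned, and the long-run behavior of the system is then defined only through its dynamics. The simplest disordered model of this kind is the fully asymmetric Sherrington--Kirkpatrick (SK) model, in which $N$ binary spins respond to one another through independent Gaussian couplings. It was introduced in the study of neural networks \citep{parisi86,hertz87}, and its synchronous version has become a benchmark for network reconstruction \citep{roudi11,mezard11} and for nonequilibrium thermodynamics \citep{aguilera23}.

An early prediction was that asymmetry destroys glassiness. From a mean-field calculation and simulations of single-site dynamics, \citet{crisanti88} concluded that the fully asymmetric system remains paramagnetic and ergodic however low the temperature. Other findings make it less clear that a finite network should forget its initial state quickly. At low temperature, two copies driven by the same noise fail to coalesce \citep{derrida87}, and without noise the synchronous network has cycles of exponential length \citep{bastolla97}. Mean-field theory also lets $N$ grow before time does, and so cannot detect traps that are rarely entered and almost never left.

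Rigorous work has largely followed the same order of limits. Mean-field limits were established by \citet{benarous95} for diffusions, by \citet{grunwald96} for Glauber dynamics, and by \citet{moynot02} in discrete time, with universality and rates of convergence supplied by \citet{dembo21} and \citet{arnese26}. These results concern empirical averages over a fixed interval of time. Much more is known about mixing for \emph{symmetric} couplings. There, single-site dynamics mixes rapidly at high temperature \citep[e.g.,][]{eldan22,wang26} and takes exponential time from the worst initial state at low temperature \citep{sellke25}. Those arguments rely on the Gibbs measure, which the asymmetric model lacks. We know of no earlier subexponential bound on the mixing time of the asymmetric model at low temperature.

In this paper we prove a polynomial bound at every positive temperature, for synchronous updates. Our approach has a parallel in the work of \citet{butts24} on biased nets. Faced with local probabilities that are incompatible as conditionals, Butts reads them as the update rule of a Markov process. Since the resulting likelihood is unavailable, he draws parameters from a prior, simulates, and takes conditional expectations (``previsions'') given part of the output. Our proof also conditions on part of a simulated run, with the coupling matrix as the parameter. Section~\ref{sec_model} states the result. Section~\ref{sec_macro} shows that no initial state can keep successive configurations correlated. Section~\ref{sec_post} contains the main entropy inequality, and Section~\ref{sec_proof} iterates it to finish the proof.

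\section{Model Specification for Asymmetric Nets} \label{sec_model}

Let $J$ be an $N\times N$ matrix of independent $\mathrm{N}(0,1/N)$ entries, including the diagonal. Fix an inverse temperature $\beta\in(0,\infty)$, and put $\phi(y)=\tanh(\beta y)$. Functions of a real variable act on arrays entry by entry. For $x\in[-1,1]^N$, let $\mu_x$ be the law of independent spins in $\{\pm1\}$ with means $x_i$, and write $\kappa(y)=\mu_{\phi(y)}$.

\subsection{Conditional Specification}

One might try to define a distribution by requiring that $\sigma_i$ have conditional mean $\phi(\sum_{j\ne i}J_{ij}\sigma_j)$ given the other spins. No such distribution exists. The conditional odds ratio of $\sigma_i$ and $\sigma_j$ would equal $e^{4\beta J_{ij}}$ by the rule for $i$, and $e^{4\beta J_{ji}}$ by the rule for $j$, and these almost surely differ.

\subsection{Markov Process Specification}

As an update rule, the specification is unproblematic. The \emph{synchronous asymmetric SK model} is the Markov chain on $\{\pm1\}^N$ with kernel
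\[
K(\sigma,\cdot)=\kappa(J\sigma).
\]
All transitions have positive probability, so there is a unique stationary law $\pi$. The mixing time $t_{\mathrm{mix}}$ is the first $t$ at which $K^t(\sigma,\cdot)$ is within total variation distance $1/4$ of $\pi$ for every $\sigma$. The mass shared by two runs at time $t$ is
\[
\Omega_t(\sigma,\sigma')=\sum_\tau\min\{K^t(\sigma,\tau),K^t(\sigma',\tau)\}.
\]

\begin{theorem} \label{thm}
For every $\beta\in(0,\infty)$ there is $A=A(\beta)<\infty$ such that, with probability tending to one as $N\to\infty$,
\[
\min_{\sigma,\sigma'}\Omega_{t_*}(\sigma,\sigma')\ge N^{-A},\qquad t_*=\lceil\log^3N\rceil .
\]
Consequently $t_{\mathrm{mix}}\le N^{A+1}$ with probability tending to one.
\end{theorem}

The second assertion follows from the first, since each block of $t_*$ steps contracts total variation distance by the factor $1-N^{-A}$.

\subsection{Notation and Basic Inequalities}

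We write $|\cdot|$ for the Euclidean norm of a vector or array. The \emph{overlap} of two vectors is $\ip vw=v\cdot w/N$, and $\|v\|^2=\ip vv$. Relative entropy is $D$, mutual information is $I$, and $\gamma$ and $\upsilon$ are the standard Gaussian and uniform spin laws in any dimension. With $Z\sim\mathrm N(0,1)$, put $f_s(y)=\E f(y+\sqrt sZ)$. Let $\psi(q)=\E\phi(Z)\phi(Z')$ for standard Gaussians of correlation $q$, and let $\chi=\psi(1)<1$. Since $\phi$ is odd, its Hermite expansion gives $|\psi(q)|\le\chi|q|$. Constants $c,C>0$ depend only on $\beta$, and $C$ may change from line to line.

We use the following standard facts.

\paragraph{Entropy:} The Donsker--Varadhan inequality states that $\E_PF\le\KL PQ+\log\E_Qe^F$. If $W$ is a function of $\mathcal F$, and the law $\mathsf M$ depends only on $W$, then
\begin{equation}
\E\KL{P(X|\mathcal F)}{\mathsf M}=I(X;\mathcal F|W)+\E\KL{P(X|W)}{\mathsf M}. \label{e_split}
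\end{equation}
In particular, the left side bounds each term on the right. The quadratic transport distance satisfies $\mathcal W_2(P,\gamma)^2\le2\KL P\gamma$ \citep{talagrand96}.

\paragraph{Gaussian Matrices:} An $N\times M$ matrix of independent $\mathrm N(0,1/N)$ entries has operator norm above $1+\sqrt{M/N}+t$ with probability at most $e^{-Nt^2/2}$ \citep{davidson01}. Next, suppose that vectors $v_1,v_2,\dots$ (at most $N$) are produced in turn, each as a function of the earlier products $Jv_m$ and of external randomness independent of $J$. Let $e_1,e_2,\dots$ be their Gram--Schmidt orthonormalization in $|\cdot|$, completed by a fixed rule if some $v_n$ adds no new direction. Then $G_n=\sqrt NJe_n$ has law $\gamma$ and is independent of the external randomness and of $G_1,\dots,G_{n-1}$. This is the usual conditioning argument for iterative algorithms \citep[see][]{bolthausen14}.

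\medskip
Two further inequalities are needed. The first prices a change in the fields that drive a path.

\begin{lemma} \label{l_change}
Let $\mathsf M,\mathsf M'$ be laws of a finite sequence of spin arrays $x_t$. Suppose that, given the past, $x_t$ has law $\kappa(y_t)$ under $\mathsf M$ and $\kappa(y'_t)$ under $\mathsf M'$, where $y_t,y'_t$ are functions of the past. For every law $\mathsf R$ and every $\varepsilon\in(0,1]$,
\[
\KL{\mathsf R}{\mathsf M'}\le(1+\varepsilon)\KL{\mathsf R}{\mathsf M}+\frac{\beta^2}{\varepsilon}\E_{\mathsf R}\sum_t|y_t-y'_t|^2 .
\]
\end{lemma}

Put $Y=\beta^2\sum_t|y_t-y_t'|^2$ and $S=\beta\sum_t(y_t-y'_t)\cdot(x_t-\phi(y_t))$. Then
\[
\log(\mathsf M/\mathsf M')=S+\sum_t\KL{\kappa(y_t)}{\kappa(y'_t)}\le S+Y/2 ,
\]
because $(\log\cosh)''\le1$. Hoeffding's lemma gives $\E_{\mathsf M}\exp(S/\varepsilon-Y/(2\varepsilon^2))\le1$. Hence $\E_{\mathsf R}S\le\varepsilon\KL{\mathsf R}{\mathsf M}+\E_{\mathsf R}Y/(2\varepsilon)$, and the claim follows. QED.

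The second says that a noisy unit loses a fixed fraction of any information, in either direction. It is an entropic form of hypercontractivity \citep{ahlswede76,nair14}. Let $\rho$ be the joint law of $g\sim\gamma$ and $x\sim\kappa(g)$. The marginal law of $x$ is $\upsilon$.

\begin{lemma} \label{l_hyper}
There is $\lambda=\lambda(\beta)\in(1/2,1)$ such that, in every dimension and for every law $P$ of $(g,x)$,
\[
\lambda\left[\KL{P_g}\gamma+\KL{P_x}\upsilon\right]\le\KL P\rho .
\]
\end{lemma}

By the chain rule and convexity it suffices to treat one coordinate. Suppose $h=\KL P\rho$ is finite, and put $h_1=h-\KL{P_g}\gamma$ and $h_2=h-\KL{P_x}\upsilon$. These are the relative entropies of $P$ with respect to $P_g\,\rho_{x|g}$ and $P_x\,\rho_{g|x}$. Let $m=\E_Px$. Since $\E_\rho[x|g]=\phi(g)$ and $\E_\rho[\phi(g)|x]=\chi x$, Pinsker's inequality gives
\[
|m-\E_P\phi(g)|\le\sqrt{2h_1},\qquad|\E_P\phi(g)-\chi m|\le\sqrt{2h_2}.
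\]
Thus $\KL{P_x}\upsilon\le m^2\le4(h_1+h_2)/(1-\chi)^2$, and so $h_1+h_2\ge c\,h$ with $c=(1+4/(1-\chi)^2)^{-1}$. The two marginal entropies therefore sum to at most $(2-c)h$. QED.

Throughout, $\theta=(1-\lambda)/\lambda<1$.

\section{Overlaps Vanish from Every Initial State} \label{sec_macro}

Our first task is to exclude traps in which the configuration stays correlated with its own past. The relevant map on the cube $[-1,1]^N$ is
\[
V(x)=\phi_{1-\|x\|^2}(Jx),
\]
which is the mean-field recursion of \citet{mezard11}. For a spin vector $\sigma$, $V(\sigma)$ is exactly the prevision of the next state. We will show that every orbit $V^t(\sigma)$ becomes small, even if $\sigma$ is chosen with knowledge of $J$.

\subsection{The Cost of Choosing an Initial State}

Fix integers $r,T,L$, and a law $\rho_0$ on $\{\pm1\}^r$ with full support. Given spin vectors $u=(u^1,\dots,u^r)$, list the vectors $V^t(u^a)$, for $a\le r$ and $0\le t\le T$, as $v_1,\dots,v_d$. Let $\Sigma$ be their matrix of overlaps. Put $u_i=(u^1_i,\dots,u^r_i)$ and $y_i=((Jv_1)_i,\dots,(Jv_d)_i)$, and define
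\[
\Delta(u)=\sup_\Psi\left\{\avg\Psi(u_i,y_i)-\log\E e^{\Psi(U,Y)}\right\}\ge0 .
\]
Here $U\sim\rho_0$ and $Y\sim\mathrm N(0,\Sigma)$ are independent, and $\Psi$ ranges over functions that are $L$-Lipschitz in $y$ and satisfy $|\Psi(\cdot,0)|\le L$. The following is a quenched form of the large deviation upper bound familiar from the mean-field literature.

\begin{proposition} \label{p_cost}
Almost surely, uniformly over all laws $\nu$ of $u$ (which may depend on $J$),
\begin{equation}
\int\Delta\,d\nu\le\frac1N\KL\nu{\rho_0^{\otimes N}}+o(1). \label{e_cost}
\end{equation}
\end{proposition}

We begin with $u\sim\rho_0^{\otimes N}$ independent of $J$. Gaussian conditioning gives $y_i=B^{T}G_{(i)}$, where $B^TB=\Sigma$ and the $G_{(i)}\in\mathbb R^d$ are independent standard Gaussians, independent of $u$. The matrix $B$ is random, but $\Theta(w,g)=\Psi(w,B^Tg)$ always belongs to the fixed class of functions that are $L\sqrt d$-Lipschitz in $g$ and bounded by $L$ at $g=0$.

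For each $\eta>0$ there is a finite set $\mathcal L$ of functions such that every $\Theta$ in this class has a majorant $\Theta_0\in\mathcal L$ with $\E e^{\Theta_0}\le e^\eta\E e^\Theta$ under $\rho_0\otimes\gamma$. To construct it, approximate the class uniformly on a large ball, and add a small constant and $2L\sqrt d$ times the distance to the ball. Then
\[
e^{N\Delta}\le e^{\eta N}\sum_{\Theta_0\in\mathcal L}\prod_i\frac{e^{\Theta_0(u_i,G_{(i)})}}{\E e^{\Theta_0}},
\]
and the right side has mean $|\mathcal L|e^{\eta N}$. By Markov's inequality and Borel--Cantelli, $\E[e^{N\Delta}|J]\le e^{2\eta N}$ for all large $N$. The Donsker--Varadhan inequality now gives (\ref{e_cost}) with error $2\eta$. QED.

We use two choices of $\rho_0$. One is uniform. The other is the law of $r$ conditionally independent spins whose common mean is uniform on $[-1,1]$. It gives mass $1/((r+1)\binom rk)$ to each string with $k$ positive entries. With this second choice, if $u^1,\dots,u^r$ are independent draws from any $\mu_x$, the right side of (\ref{e_cost}) is at most $\log(r+1)+o(1)$.

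For the rest of this section we fix a sequence of matrices for which eventually $\|J\|_\op\le3$, and for which (\ref{e_cost}) holds for all $r,T,L$ and both choices of $\rho_0$. Almost every sequence qualifies. The times and tolerances constructed below will not depend on the sequence, although the meaning of ``large $N$'' may.

\subsection{Previsions Propagate}

A random vector $v$ is \emph{$\delta$-centered at $z$} if $\E\ip{v-z}w^2\le\delta$ for every fixed $w$ with $\|w\|\le1$. It has \emph{type $(z,q)$ to within $\delta$} if, in addition, $\E|\|v\|^2-q|\le\delta$. Here $z$ lies in the cube and $\|z\|^2\le q\le1$. An \emph{orbit sample of depth $T$} is a vector $V^t(u)$, where $u\sim\mu_x$ for some $x$, and $t\le T$ is a possibly random time independent of $u$.

The next lemma is in the spirit of the projection theorem of \citet{diaconis84}, except that here the projected vector depends on the matrix.

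\begin{lemma} \label{l_weak}
For every $\varepsilon,L_0>0$ there is $\delta>0$ such that the following holds for each fixed $T$ and all large $N$. If an orbit sample $v$ of depth $T$ has type $(z,q)$ to within $\delta$, and $f:\mathbb R\to[-1,1]$ is $L_0$-Lipschitz, then $f(Jv)$ is $\varepsilon$-centered at $f_s(Jz)$, where $s=q-\|z\|^2$.
\end{lemma}

For $y\in\mathbb R^k$ with average $\bar y$, let $F(y)=|k^{-1}\sum_af(y^a)-f_s(\bar y)|$. Suppose first that $Y$ is centered Gaussian with variances $q$ and covariances $\|z\|^2$. Then $Y^a=Y_0+\sqrt sZ_a$ with independent standard $Z_a$, and
\[
F(Y)\le\Big|k^{-1}\sum_af(Y^a)-f_s(Y_0)\Big|+L_0|\bar Z| .
\]
Hoeffding's lemma gives $\log\E e^{\sqrt kF(Y)}\le K_0$, with $K_0$ depending only on $L_0$. By continuity, the bound $K_0+1$ holds whenever the covariance matrix is entrywise within some $\delta'=\delta'(k,L_0)$ of the one just described.

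Now take $\varepsilon\le1$, put $\eta=\varepsilon/16$, and suppose the conclusion fails. There is then a $w$ with $\|w\|\le1$ such that
\begin{equation}
\ip{f(Jv)-f_s(Jz)}w>\eta \label{e_dev}
\end{equation}
with probability at least $\eta$. Take $r=\lceil2k/\eta\rceil$ independent copies of $v$, with $k\ge4$. By Chebyshev's inequality, at least $k$ of them satisfy (\ref{e_dev}) with probability at least $1/2$. For distinct copies, $\E\ip{v^a-z}{v^b-z}^2\le4\delta$, and also $\E\ip{v^a-z}z^2\le\delta$. So if $\delta$ is small in terms of $k,\eta,L_0$, then with probability at least $1/4$ there are $k$ copies such that:
\begin{enumerate}
\item all of them satisfy (\ref{e_dev});
\item their overlap matrix is within $\delta'$ of the one above;
\item their average $\bar v$ satisfies $\|\bar v-z\|^2\le5/k$.
\end{enumerate}
For large $k$ these imply $\|k^{-1}\sum_af(Jv^a)-f_s(J\bar v)\|\ge\eta/2$. Since $F\le2$, the average of $F$ over sites is then at least $\eta^2/8$. Choosing $\Psi=\sqrt kF$ on this event, and $\Psi=0$ elsewhere, we obtain from (\ref{e_cost})
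\[
\tfrac14\left(\sqrt k\,\eta^2/8-K_0-1\right)\le\log(r+1)+o(1).
\]
This is false for a sufficiently large $k$ depending only on $\varepsilon$ and $L_0$. QED.

If $\|y\|\le3$, at least half of the coordinates of $y$ lie in $[-5,5]$. There is therefore $c_0=c_0(\beta)\in(0,1)$ such that
\begin{equation}
\avg\E\left[1-\phi(y_i+\sqrt sZ)^2\right]\ge c_0\qquad\text{whenever }\|y\|\le3,\ 0\le s\le1. \label{e_noise}
\end{equation}

\begin{lemma} \label{l_forget}
For every $\varepsilon>0$ and $n$ there is $\delta>0$ such that the following holds for each fixed $T$ and all large $N$. If an orbit sample $v$ of depth $T$ has type $(z,q)$ to within $\delta$, then for all $j\le n$ the vector $V^j(v)$ is $\varepsilon$-centered at $V^j(z)$, and
\[
\E\|V^j(v)-V^j(z)\|^2\le(1-c_0)^j+\varepsilon .
\]
\end{lemma}

Put $f=\phi_{1-q}$ and $s=q-\|z\|^2$. Then $f_s(Jz)=V(z)$, and $V(v)$ differs from $f(Jv)$ by at most $C|\|v\|^2-q|$ in each coordinate. We apply Lemma~\ref{l_weak} to $f$ and to $f^2$. It shows that $V(v)$ has type $(V(z),q')$, where $q'=N^{-1}\sum_i(f^2)_s((Jz)_i)$, to within a tolerance that tends to zero with $\delta$.

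For independent Gaussians $Z_1,Z_2$, the Hermite expansion gives
\[
\mathrm{Var}\,\E[\phi(y+Z_1+Z_2)|Z_1]\le\frac{\mathrm{Var}\,Z_1}{\mathrm{Var}(Z_1+Z_2)}\,\mathrm{Var}\,\phi(y+Z_1+Z_2).
\]
Take variances $s$ and $1-q$, take $y=(Jz)_i$, and average over $i$. Write $b=s/(1-\|z\|^2)\le1$, with $b=0$ if $\|z\|=1$. By (\ref{e_noise}),
\[
0\le q'-\|V(z)\|^2\le b\left(1-\|V(z)\|^2-c_0\right),\qquad 1-\|V(z)\|^2\ge c_0 .
\]
The corresponding ratio for the new type thus satisfies $b'\le(1-c_0)b$. We iterate $n$ times, choosing the tolerances backward. Finally, a vector of type $(z,q)$ to within $\delta$ has $\E\|v-z\|^2\le b+\delta+2\sqrt\delta$. QED.

The lemma applies in particular to $u\sim\mu_x$, which has type $(x,1)$ to within $1/N$.

\subsection{No Orbit Can Persist}

\begin{lemma} \label{l_orbit}
For every $\eta>0$ there is $t$ such that $\max_\sigma\|V^t(\sigma)\|\le\eta$ for all large $N$.
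\end{lemma}

Fix a small $\varepsilon>0$, and choose $n$ with $(1-c_0)^n\le\varepsilon^2/8$ and $\chi^n\le\varepsilon$. We first show that every orbit nearly repeats itself.

Given $k$ and $\delta_1$, Ramsey's theorem provides a bound $T_1$ with the following property. Among the multiples of $n$ below $T_1$ there are $k$ times $t$ for which the squared norms of the vectors $V^t(\sigma)$ agree to within $\delta_1$, and so do their pairwise overlaps. Let $v$ be a uniform choice among these vectors, and let $z=\E v$. The covariance operator of $v$ has norm at most $2/k+\delta_1$. So $v$ is an orbit sample of type $(z,\E\|v\|^2)$ to within $2/k+\delta_1$.

For large $k$ and small $\delta_1$, Lemma~\ref{l_forget} gives $\E\|V^n(v)-V^n(z)\|^2\le\varepsilon^2/4$. Two of the $k$ vectors therefore have images under $V^n$ within distance $\varepsilon$. Hence, with $T_0=T_1+n$, every $\sigma$ admits times $t_1$ and $\ell\ge n$, with $t_1+\ell\le T_0$, such that
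\[
x=V^{t_1}(\sigma)\quad\text{satisfies}\quad\|V^\ell(x)-x\|\le\varepsilon .
\]

We now restart from $u\sim\mu_x$, and put $v_j=V^j(u)$ and $q_j=\|v_j\|^2$. By Lemma~\ref{l_forget}, for large $N$,
\begin{equation}
\E\|v_j-V^j(x)\|^2\le\varepsilon^2\qquad(n\le j\le T_0+n). \label{e_track}
\end{equation}
In particular $\E\|v_\ell-x\|\le2\varepsilon$. Apply (\ref{e_cost}) with $r=1$ and $\rho_0$ uniform. Its right side is $B_x+o(1)$, where
\[
B_x=\E\avg\log(1+u_ix_i)\le\log2 .
\]
Let $y^j$ denote the coordinate corresponding to $Jv_j$. For $j<T_0+n$, use
\[
\Psi(U,y)=\log\left(1+(1-\sqrt\varepsilon)\,U\phi_{1-q_{\ell-1}}(y^{\ell-1})\right)+\varepsilon^{1/4}\phi_{1-q_j}(y^j)^2 .
\]
Under the reference law $U$ is symmetric and independent of $Y$. The first term therefore drops out of $\E e^\Psi$, and Hoeffding's lemma gives $\log\E e^\Psi\le\varepsilon^{1/4}\psi(q_j)+\sqrt\varepsilon/8$.

On the actual data, the second term averages over sites to $\varepsilon^{1/4}q_{j+1}$. The first is $\log(1+(1-\sqrt\varepsilon)u_i(v_\ell)_i)$. Replacing $v_\ell$ by $x$ changes its expected site average by at most $2\sqrt\varepsilon$. By concavity of the logarithm, that average is then at least $(1-\sqrt\varepsilon)B_x-2\sqrt\varepsilon\ge B_x-3\sqrt\varepsilon$. The quantity $B_x$ thus cancels from (\ref{e_cost}), leaving
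\[
\E q_{j+1}\le\chi\,\E q_j+4\varepsilon^{1/4}
\]
for large $N$. For $j=T_0+n-t_1\ge n$, this yields $\E q_j\le\varepsilon+4\varepsilon^{1/4}/(1-\chi)$. By (\ref{e_track}), $\|V^{T_0+n}(\sigma)\|\le C\varepsilon^{1/8}$. QED.

\emph{Remark:} The restart carries $B_x$ units of information per site about $J$. If $x$ recurs, all of that information is spent on making $u_i$ correlated with the later fields at site $i$. None remains to make those fields non-Gaussian, and Gaussian fields shrink the orbit.

\subsection{From Orbits to Overlaps}

\begin{proposition} \label{p_macro}
For every $\varepsilon>0$ and $M$ there is $t_0$ such that the following holds with probability tending to one over $J$. For any two independent runs $\sigma_t,\sigma'_t$, from any initial states, any two distinct members of the list $(\sigma_t,\sigma'_t:t_0\le t\le t_0+M)$ have expected absolute overlap at most $\varepsilon$.
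\end{proposition}

It suffices to prove this for all large $N$ along our fixed sequence. Write
\[
\sigma_t-V^t(\sigma_0)=\sum_{j=0}^{t-1}\left[V^j(\sigma_{t-j})-V^{j+1}(\sigma_{t-j-1})\right].
\]
Given $\sigma_{t-j-1}$, the state $\sigma_{t-j}$ has law $\mu_x$ with $x=V(\sigma_{t-j-1})$. By Lemma~\ref{l_forget}, each summand is $o(1)$-centered at zero. With Lemma~\ref{l_orbit}, we obtain for every $\delta>0$ a time $t_1$ at which $\sigma_{t_1}$ is $\delta$-centered at zero, from every initial state. By the Markov property the same holds at all later times. This settles overlaps between independent runs.

For overlaps within a run, take $r$ independent runs $\sigma^a_t$ of fixed length from the same $\sigma_0$. Apply (\ref{e_cost}) with $T=0$ and $\rho_0$ uniform, taking as $u$ the collection of all their states. The entropy term is $\log2+\E N^{-1}\sum_i\Lambda(u_i,y_i)$, where
\[
\Lambda(w,y)=\sum_{a,t}\log\left(1+w^a_{t+1}\phi(y^a_t)\right)
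\]
is Lipschitz in $y$. Testing with $\Psi+\Lambda$ therefore gives
\[
\E\Big[\avg\Psi(u_i)-\log\E^*e^\Psi\Big]\le\log2+o(1).
\]
Under $\E^*$, we draw $Y\sim\mathrm N(0,\Sigma)$ and then draw independent spins $w^a_{t+1}$ with means $\phi(Y^a_t)$.

Put $c^a_{s,t}=\ip{\sigma^a_s}{\sigma^a_t}$, and fix $t_1\le s<t$. Take
\[
\Psi=r^{-1/2}\sum_a\pm\left(w^a_{s+1}w^a_{t+1}-\psi(c^a_{s,t})\right),
\]
with signs chosen so that the site average is $r^{-1/2}\sum_a|c^a_{s+1,t+1}-\psi(c^a_{s,t})|$. If the overlaps between different runs at times $s,t$ vanished, the summands would be independent and centered under $\E^*$, giving $\log\E^*e^\Psi\le1/2$. Now $|\Psi|\le2\sqrt r$, and $\E^*e^\Psi$ is continuous in these overlaps. So $\E\log\E^*e^\Psi\le1$ once $\delta$ is small in terms of $r$. It follows that, for large $N$,
\[
\E|c^1_{s+1,t+1}|\le\chi\,\E|c^1_{s,t}|+2/\sqrt r .
\]
Choose $n$ and $r$ with $\chi^n+2/((1-\chi)\sqrt r)\le\varepsilon$. Then choose $\delta\le\varepsilon^2$ and $t_1$ as above, and set $t_0=t_1+n$. QED.

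\section{Posterior Resampling for Asymmetric Nets} \label{sec_post}

Small overlaps do not imply mixing, since the state space could still split into classes that overlaps cannot distinguish. To exclude this possibility we work with the joint law of the couplings and the path.

From now on we follow two runs at once, and write $X_t=(\sigma_t,\sigma'_t)$ for the $N\times2$ array of their states. The \emph{reference law} $Q$ of $(J,X_0,\dots,X_T)$ draws $J$ from its Gaussian prior, draws $X_0$ uniformly and independently, and then draws $X_{t+1}\sim\kappa(JX_t)$. Let $Q_h$ be the law of $(J,X_h)$ under $Q$. For a matrix $J'$, let $\nu^{J'}_n$ be the law of $X_n$ from a uniform start when the couplings are $J'$.

List the columns of $X_0,\dots,X_T$ in order as $v_1,\dots,v_M$, where $M=2T+2$, with Gram--Schmidt vectors $e_n$ and $G_n=\sqrt NJe_n$. Let $p_n$ be the projection of $v_n$ on the span of $e_1,\dots,e_{n-1}$. The quantity
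\[
\mathcal S=\sum_n|p_n|^2
\]
measures the extent to which the path reuses directions of $J$.

\subsection{Little Information Implies Little Reuse}

\begin{lemma} \label{l_reuse}
There is $c_1>0$ such that, for large $N$ and $1\le T\le N^{1/3}$, there is an event $\mathcal G\subseteq\{\|J\|_\op\le3\}$ with $Q(\mathcal G^c)\le e^{-c_1N}$ and the following property. Every law $P$ with $P(\mathcal G)=1$ satisfies $\E_P\mathcal S\le C(\KL PQ+T^2)$.
\end{lemma}

We have $Jv_n=Jp_n+\sqrt{1-\|p_n\|^2}\,G_n$. Under $Q$, the vector $G_n$ has law $\gamma$ given $v_1,\dots,v_{n+1}$ and $G_1,\dots,G_{n-1}$. Given these variables, $v_{n+2}$ therefore has independent coordinates with mean $V(p_n)$, where we use the same formula for $V$ outside the cube. Let $\xi_{n+2}$ be the projection of $v_{n+2}-V(p_n)$ on the span of $e_1,\dots,e_{n+1}$. Put $\xi_1=0$, $\xi_2=p_2$, and $\mathcal N=\sum_n|\xi_n|^2$.

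For a projection $\Pi$ of rank $d$ and a vector $x$ of independent centered spins, Hoeffding's lemma gives, with $g\sim\gamma$,
\[
\E e^{|\Pi x|^2/4}=\E e^{g\cdot\Pi x/\sqrt2}\le\E e^{|\Pi g|^2/4}=2^{d/2}.
\]
Successive conditioning yields $\E_Qe^{\mathcal N/4}\le2^{M^2/2}$.

Let $\mathcal G$ be the event that $\|J\|_\op\le3$, that $\mathcal N\le(0.02)^2N$, and that the matrix $(Je_1,\dots,Je_M)$ has operator norm at most $1.1$. Each condition fails with exponentially small $Q$-probability.

Since $\phi'\ge0$ has integral $2$, the odd function $\phi_s$ is $\sqrt{2/(\pi s)}$-Lipschitz. On $\mathcal G$, whenever $\|p_n\|^2\le0.1$, we thus have
\[
|p_{n+2}|\le1.1\sqrt{2/(0.9\pi)}\,|p_n|+|\xi_{n+2}|\le0.93\,|p_n|+|\xi_{n+2}| .
\]
By induction $\|p_n\|\le0.02/0.07<\sqrt{0.1}$ for all $n$, so this inequality always applies. It gives $\sqrt{\mathcal S}\le0.93\sqrt{\mathcal S}+\sqrt{\mathcal N}$. Finally, $\E_P\mathcal N\le4\KL PQ+2M^2\log2$ by the Donsker--Varadhan inequality. QED.

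\subsection{Hiding Recent Fields}

We now come to the main inequality. It applies to any law $P$ that essentially follows the chain after some time $h$, however its state at that time depends on $J$.

\begin{proposition} \label{p_main}
There are $\zeta_0<1$ and $C_0$, depending only on $\beta$, with the following property. Let $\zeta\in[\zeta_0,1)$, and let $h\ge0$ and $H\ge1$ be integers with $\zeta^H\le1/2$. Put $T=h+2H$, and suppose $2T+2\le N$. Let $P$ be a law of $(J,X_0,\dots,X_T)$ under which $\|J\|_\op\le3$, such that $\KL PQ\le B$ and
\begin{equation}
\E\KL{P(X_{>h}|J,X_{\le h})}{Q(X_{>h}|J,X_{\le h})}\le1. \label{e_follow}
\end{equation}
With all expectations taken under $P$, put
\[
\Gamma=(1-\zeta)B+\frac{\E\mathcal S}{(1-\zeta)H}+N\zeta^H+1 .
\]
Then there is $s$ with $h\le s<T$ such that
\begin{align}
\E\KL{P(X_T|J)}{\nu^J_{T-s-1}}&\le C_0\Gamma, \label{e_forward}\\
\E\left[-\log\Omega_{T-s}(X_s)\right]&\le C_0\Gamma. \label{e_meet}
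\end{align}
\end{proposition}

The proof occupies the rest of this section. Fix for now a time $a$ with $h\le a<h+H$. Let $E_t$ be the $N\times2$ array of Gram--Schmidt vectors belonging to $X_t$, and put $g_t=\sqrt NJE_t$. For $s\ge a$, let $\Pi_s$ be the projection on the columns of $E_a,\dots,E_{s-1}$, with $\Pi_a=0$, and put
\[
J_s=J(\mathrm{Id}-\Pi_s),\qquad W_s=(J_s,X_0,\dots,X_{s-1}),\qquad\mathcal F_s=(J,X_0,\dots,X_s).
\]
Thus $W_s$ records the past and the couplings, except for the fields $g_a,\dots,g_{s-1}$. The pairs $(W_s,X_s)$ and $(W_{s+1},g_s)$ determine one another.

For $a\le s<T$, let $\mathbf X=(X_{s+1},\dots,X_T)$ be the future path. For an array of fields $y$, let $\mathsf M^y$ be the law of a path whose first state is drawn from $\kappa(y)$, and which then evolves with couplings $J_{s+1}$. The errors made by hiding fields are measured by
\[
d_s=\E|JX_s-g_s|^2,\qquad o_s=\E\sum_{s<t<T}|\Pi_{s+1}X_t|^2,\qquad r_s=1+d_s+o_s .
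\]
By (\ref{e_follow}), the chain rule, and Lemma~\ref{l_change} with $\varepsilon=1$,
\begin{equation}
m_s:=\E\KL{P(\mathbf X|\mathcal F_s)}{\mathsf M^{g_s}}\le2+\beta^2(d_s+9o_s)\le Cr_s. \label{e_m}
\end{equation}
We split $m_s=m_s'+m_s''$ by the chain rule, into the contribution of $X_{s+1}$ and that of the later states.

\subsubsection{The Hidden Fields are Nearly Gaussian}

Define
\[
\alpha_s=\E\KL{P(g_s|W_{s+1})}\gamma,\qquad\bar\alpha_s=\E\KL{P(X_{s+1}|W_{s+1})}\upsilon .
\]
By (\ref{e_split}),
\begin{equation}
\E\KL{P(g_s,X_{s+1}|W_{s+1})}\rho\le\alpha_s+m'_s. \label{e_joint}
\end{equation}
Lemma~\ref{l_hyper} therefore gives
\begin{equation}
\bar\alpha_s\le\theta\alpha_s+2m_s. \label{e_alpha}
\end{equation}

Let $Q^a$ agree with $Q$ through time $a$, and thereafter draw $X_{t+1}\sim\kappa(g_t)$. Under $Q^a$, and for fixed $X_0,\dots,X_s$, the likelihood of these states involves $J$ only through $g_0,\dots,g_{s-1}$. So, given $W_{s+1}$, the array $g_s$ has law $\gamma$ and $X_{s+1}$ is uniform.

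Let $b_s$ be the relative entropy between the laws of $(W_s,X_s)$ under $P$ and $Q^a$. Then $b_a\le B$. By the chain rule, both $b_s-\alpha_s$ and $b_{s+1}-\bar\alpha_s$ equal the relative entropy between the two laws of $W_{s+1}$. With (\ref{e_alpha}), we obtain
\[
(1-\theta)\alpha_s\le b_s-b_{s+1}+2m_s .
\]
We sum over $a\le s<T$ with the decreasing weights $w_s=(1-\zeta)\zeta^{s-a}$. Since $b_s\ge0$, summation by parts gives
\begin{equation}
\sum_sw_s\alpha_s\le C\Big[(1-\zeta)B+\sum_sw_sr_s\Big]. \label{e_budget}
\end{equation}

\subsubsection{The Final State Forgets the Hidden Fields}

Write $\tau=X_T$, and put
\[
I_s=I(X_s;\tau|W_s),\qquad i_s=I(\mathcal F_s;\tau|W_{s+1}).
\]
We will bound each of these in terms of the other. Abbreviate $W=W_{s+1}$.

First, (\ref{e_split}) gives $I(\mathcal F_s;\tau|W,g_s)\le m_s$ and $I(g_s;\tau|W,X_{s+1})\le m''_s$. The second bound and (\ref{e_joint}) imply
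\[
\E\KL{P(g_s,X_{s+1}|W,\tau)}\rho\le\alpha_s+m_s+I_{s+1}.
\]
By Lemma~\ref{l_hyper}, applied given $(W,\tau)$, the left side is at least $\lambda[I(g_s;\tau|W)+I_{s+1}]$. Rearranging, and using $i_s=I(g_s;\tau|W)+I(\mathcal F_s;\tau|W,g_s)$, we find
\begin{equation}
i_s\le\theta I_{s+1}+2\alpha_s+3m_s. \label{e_contract}
\end{equation}

For the converse we resample the future from its posterior. Given $(\mathcal F_s,\tau)$, draw $\mathbf X'$ from $P(\mathbf X|W,\tau)$, and let $\mathsf R$ be the law of $\mathbf X'$ given $\mathcal F_s$. The final state under $\mathsf R$ has law $P(\tau|\mathcal F_s)$. Moreover, $(W,\mathbf X')$ has the same law as $(W,\mathbf X)$, and $I(\mathbf X';\mathcal F_s|W)\le i_s$. Since $\kappa(0)=\upsilon$, the identity (\ref{e_split}) gives
\[
\E\KL{\mathsf R}{\mathsf M^0}\le i_s+\E\KL{P(\mathbf X|W)}{\mathsf M^0}\le i_s+\bar\alpha_s+m''_s .
\]
Let $J'$ be either $J$ or $J_s$. In both cases $|(J'-J_{s+1})X|\le3|\Pi_{s+1}X|$. The projection $\Pi_{s+1}$ is a function of $W$, so the expected sum of $|\Pi_{s+1}X'_t|^2$ along the resampled path is again $o_s$.

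Fix $\varepsilon\in(0,1]$ with $\theta'=(1+\varepsilon)\theta<1$. Use Lemma~\ref{l_change} to replace $J_{s+1}$ by $J'$ in $\mathsf M^0$, and then pass to the final state. With (\ref{e_m}) and (\ref{e_alpha}), the result is
\begin{equation}
\E\KL{P(\tau|\mathcal F_s)}{\nu^{J'}_{T-s-1}}\le(1+\varepsilon)i_s+C(\alpha_s+r_s). \label{e_resample}
\end{equation}
When $J'=J_s$, the comparison law depends only on $W_s$, so the left side is at least $I_s$ by (\ref{e_split}). Combining this with (\ref{e_contract}) yields
\[
I_s\le\theta'I_{s+1}+C(\alpha_s+r_s)\qquad(a\le s<T).
\]

Take $\zeta_0=\sqrt{\theta'}$. We have $I_T\le2N\log2$ and $w_{T-1}\le\zeta^H$. Multiplying the recursion for $I_{s+1}$ by $w_s=w_{s+1}/\zeta$ and summing gives
\[
\sum_sw_sI_{s+1}\le2N\zeta^H+\frac{\theta'}\zeta\sum_sw_sI_{s+1}+C\sum_sw_s(\alpha_s+r_s).
\]
Because $\theta'/\zeta\le\zeta_0<1$, the middle term can be absorbed. By (\ref{e_budget}) and (\ref{e_contract}),
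\begin{equation}
\sum_sw_s(i_s+\alpha_s+r_s)\le C\Big[(1-\zeta)B+N\zeta^H+\sum_sw_sr_s\Big]. \label{e_total}
\end{equation}

It remains to choose $a$. Put $\omega_j=\E\sum_{t>j}|E_j^TX_t|^2$. Then $\sum_j\omega_j\le\E\mathcal S$ and $o_s\le\sum_{j=a}^s\omega_j$. Also $|v_n-\sqrt Ne_n|^2\le2|p_n|^2$, so that $\sum_sd_s\le18\,\E\mathcal S$. Neither $\omega_j$ nor $d_j$ depends on $a$, and
\[
\sum_sw_s(d_s+o_s)\le\sum_{j\ge a}\zeta^{j-a}(d_j+\omega_j).
\]
The sum of the right side over the $H$ possible values of $a$ is at most $19\,\E\mathcal S/(1-\zeta)$. For some $a$, the right side of (\ref{e_total}) is therefore at most $C\Gamma$. The weights sum to at least $1/2$, so for some $s$,
\begin{equation}
i_s+\alpha_s+r_s\le C\Gamma. \label{e_good}
\end{equation}
We fix this $a$ and $s$. Inequality (\ref{e_forward}) now follows from (\ref{e_resample}) with $J'=J$, together with (\ref{e_split}).

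\subsubsection{The Two Runs Can Meet}

We now use $\mathsf M^y$ for a single run, with $y\in\mathbb R^N$. The cost of making a run started from fields $y$ follow the path law $\mathsf R$ is
\[
\mathcal C(\mathsf R,y)=\KL{\mathsf R}{\mathsf M^y}+\E_{\mathsf R}\sum_{s<t<T}|\Pi_{s+1}\sigma_t|^2 .
\]
Let $c_W(y,y')$ be the minimum of $\mathcal C(\mathsf R,y)+\mathcal C(\mathsf R',y')$ over pairs of path laws having the same law for the final state. This function depends only on $W$. By Lemma~\ref{l_change},
\begin{equation}
c_W(y_1,y_1')\le2c_W(y,y')+\beta^2\left(|y-y_1|^2+|y'-y'_1|^2\right). \label{e_lip}
\end{equation}

We first find a random pair of fields for which the cost is small. Let $g$, $\mathbf x$ and $\tau^1$ be the first columns of $g_s$, $\mathbf X$ and $\tau$. Let $(\hat g,\hat{\mathbf x})$ be a conditionally independent copy of $(g,\mathbf x)$ given $(W,\tau^1)$. Both paths end at $\tau^1$. Their laws $\mathsf R,\mathsf R'$ given $(W,g,\hat g)$ are therefore admissible in the definition of $c_W(g,\hat g)$. By data processing,
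\[
I(g,\mathbf x;\hat g|W)\le I(\tau^1;\hat g|W)=I(\tau^1;g|W)\le i_s .
\]
So (\ref{e_split}) gives
\[
\E\KL{\mathsf R}{\mathsf M^g}=I(\mathbf x;\hat g|W,g)+\E\KL{P(\mathbf x|W,g)}{\mathsf M^g}\le i_s+m_s .
\]
The same holds for $\mathsf R'$ by symmetry, whence $\E c_W(g,\hat g)\le2(i_s+m_s+o_s)$.

Given $W$, the pair $(g,\hat g)$ has expected relative entropy at most $2\alpha_s+i_s$ with respect to $\gamma$. For the two columns of $g_s$, the corresponding quantity is $\alpha_s$. By Talagrand's inequality, these two pairs can be coupled, given $W$, at mean squared distance at most $4(3\alpha_s+i_s)$. It follows from (\ref{e_lip}) and (\ref{e_good}) that $\E c_W(g_s)\le C\Gamma$.

Finally, we restore the hidden fields. Take the optimal pair of path laws for $c_W(g_s)$, with common final law $\xi$, and put $n=T-s$. Lemma~\ref{l_change}, followed by passage to the final state, gives
\[
\KL\xi{K^n(\sigma_s,\cdot)}+\KL\xi{K^n(\sigma'_s,\cdot)}\le C\left(c_W(g_s)+|JX_s-g_s|^2\right).
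\]
For any laws $\xi,\mu,\mu'$, the inequalities of Jensen and Cauchy--Schwarz give
\[
\KL\xi\mu+\KL\xi{\mu'}\ge-2\log\sum\sqrt{\mu\mu'}\ge-\log\Big(2\sum\min\{\mu,\mu'\}\Big).
\]
Taking expectations proves (\ref{e_meet}), and with it Proposition~\ref{p_main}. QED.

\emph{Remark:} If fresh couplings were drawn at every step, Lemma~\ref{l_hyper} alone would make information decay geometrically, much as it does in noisy circuits \citep{evans99}. Hiding a field makes it nearly fresh again, at a price determined by how much the future reuses its direction. The total price $\mathcal S$ can be as large as a constant multiple of $B$. However, only a bounded number of directions receive appreciable weight, and we are free to choose their position among $H$ candidates.

\section{Application to the Mixing Time} \label{sec_proof}

We can now prove Theorem~\ref{thm}. Suppose that, for some $A$ and $\varepsilon_0>0$ and infinitely many $N$, the event $\{\min\Omega_{t_*}<N^{-A}\}$ has probability at least $\varepsilon_0$. We will derive a contradiction whenever $A$ exceeds a constant depending only on $\beta$.

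\subsection{Procedure}

Intersect this event with $\{\|J\|_\op\le3\}$ and with the event of Proposition~\ref{p_macro}, whose parameters are fixed below. For large $N$ the intersection has probability at least $\varepsilon_0/2$. Draw $J$ conditionally on it, start two independent runs from a pair $X_0$ minimizing $\Omega_{t_*}$, and let $\mathbf P_t$ be the law of $(J,X_t)$.

Let $\zeta\in[\zeta_0,1)$ be a constant, also fixed below, and put $H=\lceil\log N/\log(1/\zeta)\rceil$. We say that $(B,p)$ is \emph{attained at time $t$} if there are a probability law $\mathbf L$ and an integer $h\le2H$ with
\[
(1-p)\,\mathbf L\le\mathbf P_t,\qquad\KL{\mathbf L}{Q_h}\le B .
\]
Whenever $(1-p)\mathbf L\le\mathbf P_t$ with $p\le1/2$, the $J$-marginal of $\mathbf L$ has relative entropy at most $\log(4/\varepsilon_0)$ with respect to the prior.

\paragraph{The First Round:} Put $\delta=c_1/8$, with $c_1$ from Lemma~\ref{l_reuse}. Choose constants $\zeta_1\in[\zeta_0,1)$ and $H_1$ such that $\zeta_1^{H_1}\le1/2$ and $C_0(2(1-\zeta_1)+\zeta_1^{H_1})\le\delta/4$. Let $P$ be the law of $J$ and of the states at times $t_0,\dots,t_0+2H_1$, reindexed to start at zero. Then (\ref{e_follow}) holds with $h=0$, and
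\[
\KL PQ\le2N\log2+\log(2/\varepsilon_0)\le2N .
\]
The number $M$ of columns is fixed. The ratio $\mathcal S/N$ is bounded by $M$, and tends to zero with the pairwise overlaps of the columns. Proposition~\ref{p_macro} therefore lets us choose $t_0$ so that $C_0\E\mathcal S/((1-\zeta_1)H_1)\le\delta N/4$. By (\ref{e_forward}), $(\delta N,0)$ is attained at time $t_0+2H_1$ for large $N$.

\paragraph{Later Rounds:} Suppose $(B,p)$ is attained at time $t$ by $\mathbf L$ and $h$. Put $p'=(B+1)/(c_1N)$, and suppose $p+p'\le1/2$. Let $T=h+2H\le4H$, and obtain $P^0$ by reweighting $Q$ with the density $(d\mathbf L/dQ_h)(J,X_h)$. Then $\KL{P^0}Q\le B$. Under $P^0$, the pair $(J,X_h)$ has law $\mathbf L$, and the later states follow the chain.

Let $P=P^0(\cdot|\mathcal G)$, with $\mathcal G$ from Lemma~\ref{l_reuse}. Splitting the relative entropy over $\mathcal G$ and its complement gives
\[
B\ge P^0(\mathcal G)\KL PQ+c_1N\,P^0(\mathcal G^c)-\log2 .
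\]
Thus $P^0(\mathcal G^c)\le p'$ and $\KL PQ\le2B+2$. Also $\KL P{P^0}\le\log2$, which implies (\ref{e_follow}) by the chain rule. Lemma~\ref{l_reuse} gives $\E_P\mathcal S\le C(B+H^2)$. In Proposition~\ref{p_main} we may therefore take
\[
\Gamma\le(1-\zeta)(2B+2)+\frac{C(B+H^2)}{(1-\zeta)H}+2 .
\]
Fix $\zeta$ so that $2C_0(1-\zeta)\le1/4$. Since $H$ grows like $\log N$, there is $C_1=C_1(\beta)$ such that, for large $N$,
\begin{equation}
C_0\Gamma+\log(4/\varepsilon_0)\le B/2+C_1\log N. \label{e_half}
\end{equation}
For $h\le s\le T$, we have $(1-p-p')P(J,X_s)\le\mathbf P_{t+s-h}$. So (\ref{e_forward}) shows that $(B/2+C_1\log N,\ p+p')$ is attained at time $t+2H$.

\subsection{Results}

Starting from $(\delta N,0)$, perform $\lceil\log_2N\rceil$ rounds. After $k$ rounds, $B\le2^{-k}\delta N+2C_1\log N$. The sum of all the $p'$, including that of one further round, is at most $(2\delta N+O(\log^2N))/(c_1N)=1/4+o(1)$. Every round is therefore permitted, and we end with $B\le3C_1\log N$.

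In the further round we use (\ref{e_meet}) in place of (\ref{e_forward}). By (\ref{e_half}) and Jensen's inequality, $\E_P\Omega_n(X_s)\ge N^{-3C_1}$, where $n=T-s$. Hence
\[
\E_{\mathbf P_t}\Omega_n\ge\tfrac12N^{-3C_1}
\]
for some $t$ with $t+n=O(\log^2N)\le t_*$. The shared mass of two laws is jointly concave, and does not decrease when the same kernel is applied to both. Therefore
\[
\Omega_{t_*}(X_0)\ge\Omega_{t+n}(X_0)\ge\E[\Omega_n(X_t)|J].
\]
By our choice of $J$ and $X_0$, the left side is below $N^{-A}$. Taking expectations gives a contradiction for $A=3C_1+1$. QED.

\section{Discussion}

\subsection{The Size of the Exponent}

We have not tried to optimize $A(\beta)$, and we expect the true mixing time to be of order $\log N$. The source of the loss is visible in the proof. A hidden direction has overlap of order $N^{-1/2}$ with each later state, and so costs a constant amount of relative entropy at each of the roughly $\log N$ remaining steps. The halving in (\ref{e_half}) stops at this level. To reach a logarithmic bound one would need to show that these small perturbations are themselves forgotten, which we have not done.

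\subsection{Other Update Schemes and Couplings}

Theorem~\ref{thm} concerns synchronous updates, Gaussian couplings, and zero external field. Under single-site updates, successive states have overlap close to one. In an external field, all states share a common component. In either case $\mathcal S$ is of order at least $N$, and the reference model of Section~\ref{sec_post} would have to retain the predictable part of each field. We leave these extensions open. Lemma~\ref{l_hyper} and Proposition~\ref{p_main} do not depend on the temperature except through their constants, which suggests that the method may apply to other noisy networks with independent couplings.

\section{Conclusion}

The asymmetric SK model has a simple mechanism and no tractable steady state. We have shown that its synchronous dynamics nevertheless reaches that steady state in polynomial time, from every initial configuration and at every positive temperature. The steady state can thus be sampled efficiently by running the network, and the ergodicity predicted by mean-field theory is not undone by rare traps of exponential lifetime. The proof never evaluates the stationary distribution. As in simulation-based inference for biased nets, it is enough to know the prior and the mechanism, and to reason about the posterior given part of a simulated run.

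\end{document}
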